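\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cross}{cr}

\title{Transience and escape rates for random rotors\\ of long period in $\Z^d$, $d\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a rotor walk, each vertex sends the walker along its edges in a fixed cyclic order. We choose the order and its starting point uniformly at random, independently at each vertex of $\Z^d$. We show that the walk is almost surely transient in every dimension $d\ge3$, provided the degree is made large by allowing parallel edges or edges of longer range. Moreover, of $n$ particles released in turn from the origin, $\alpha n+O(n^{19/20})$ escape, where $\alpha$ is the escape probability of random walk. Thus random rotors attain Schramm's upper bound.
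\end{abstract}

\section{Introduction}

A \emph{rotor walk} replaces the random choices of a random walk by a periodic list of instructions at each vertex. Priezzhev, Dhar, Dhar and Krishnamurthy \cite{PDDK} considered the case in which the lists start at independent uniformly random positions. Does such a walk obey P\'olya's theorem, being recurrent in the plane and transient from dimension $3$ on? This is one of the questions raised by Florescu, Ganguly, Levine and Peres \cite{FGLP}.

Bou-Rabee and Peres \cite{BP} recently proved recurrence for clockwise rotors on $\Z^2$. They also proved recurrence on \emph{every} graph of maximum degree three, so transience cannot follow from dimension alone. Independent uniform rotors are known to be transient on regular trees of degree at least four \cite{AH11}, and on a planar graph whose lists create a strong bias \cite{BP}. The transient configurations studied on $\Z^3$ have a direction of escape built into them. They include the aligned rotors of \cite{FGLP}, the configurations of He \cite{He} and Chan \cite{Chan20}, and the wired spanning forest oriented toward infinity \cite{Chan19}. In this paper we prove transience in all dimensions $d\ge3$ for independent rotors with no preferred direction, when the lists are long and random. We also find the exact escape rate.

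Here is the formal setting. Graphs are connected and locally finite. They may have parallel edges but no loops. Each edge consists of two opposite \emph{arcs}, and $D_x$ denotes the number of arcs leaving $x$. A \emph{rotor mechanism} gives a cyclic order of the arcs leaving each vertex, and a \emph{rotor configuration} says which of them is to be used first. Together they determine a linear order of the arcs leaving $x$, the \emph{stack} at $x$. The successive exits of a rotor walk from $x$ run through this stack periodically. The walk either visits every vertex infinitely often or visits every vertex finitely often. In the second case it is \emph{transient}.

By \emph{random rotors} we mean independent, uniformly ordered stacks. A statement that holds almost surely for random rotors therefore holds, for almost every mechanism, almost surely for independent uniform initial rotors.

Let $\Z^d_{r,m}$ be the graph on $\Z^d$ with $m$ edges between $x$ and $y$ whenever $0<\|x-y\|_1\le r$. For example, the walk on $\Z^d_{1,m}$ takes nearest neighbor steps, and each site repeats a random word containing each of the $2d$ directions $m$ times. The graph $\Z^d_{r,1}$ is simple, and each rotor serves each neighbor once per period.

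\begin{theorem}\label{t.transient}
There is an absolute constant $M_0$ such that if $d\ge3$ and $rm\ge 4M_0$, then rotor walk on $\Z^d_{r,m}$ with random rotors is almost surely transient.
\end{theorem}

The constant $M_0$ is large, and the proof uses the randomness of the mechanism. So the case $r=m=1$ with a prescribed mechanism, which is the form of the question in \cite{FGLP}, is not settled here.

Now release $n$ particles from the origin $o$, one after another and without resetting the rotors. Stop each one if it comes back to $o$, and let $I(n)$ be the number that never do. Schramm showed (see \cite[Theorem 10]{HP}) that for any stacks
\[ \limsup_{n\to\infty} \frac{I(n)}{n}\le\alpha, \]
where $\alpha$ is the probability that simple random walk on the same graph never returns to $o$. There are configurations on $\Z^d$ with $I(n)=0$ for all $n$ \cite{AH12}. Chan \cite{Chan20} showed that some configuration attains Schramm's bound, and asked whether independent uniform rotors do. On our lattices they do.

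\begin{theorem}\label{t.rate}
Under the hypotheses of Theorem~\ref{t.transient}, almost surely
\[ I(n)=\alpha n+O(n^{19/20}). \]
\end{theorem}

Transience needs no symmetry of the graph. Say that a graph \emph{contains a cubic lattice of thickness $M$} if $M=mb$ and there are disjoint sets $B_z$, $z\in\Z^3$, of $b$ vertices each, with the following property: whenever $z$ and $z'$ are neighbors, each vertex of $B_z$ is joined to each vertex of $B_{z'}$ by at least $m$ edges. We call the sets $B_z$ \emph{blocks}.

\begin{theorem}\label{t.general}
On any graph that contains a cubic lattice of thickness at least $M_0$, rotor walk with random rotors is almost surely transient.
\end{theorem}

The proofs apply Wilson's cycle popping \cite{Wilson} to a single period of each rotor. The walk is transient unless popping empties the stacks. A vertex with $\kappa$ extra edges leading directly to infinity is unlikely to lose much of its stack. Our main tool, Lemma~\ref{l.key}, says that a vertex with \emph{effective conductance} $\kappa$ to infinity does essentially as well. We prove it by adding $\lambda\kappa$ extra edges and continuing the resulting identity to $\lambda=-1$. The conductance must be measured in the graph left after popping, and Section~\ref{s.energy} provides a network that stays well connected as arcs are removed.

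Several ingredients have precedents. Sabot \cite{Sabot} proved transience in Dirichlet environments by perturbing the weights of the underlying urns. Our determinant identity is analogous to the Ward identities of Disertori, Spencer and Zirnbauer \cite{DSZ}. Freezing vertices in order to control random loops is in the spirit of recent work on the quantum Heisenberg ferromagnet \cite{OAI}. The binary trees of bad sites in Section~\ref{s.energy} are a standard device in dependent percolation; see R\'ath \cite{Rath}. No result from these four papers is used.

\section{Cycle popping with negatively many exits}

Let $w$ be a nonnegative integer function on the vertices. For an arc $e$ leaving $x$, let $N_w(e)$ be the number of times $e$ occurs among the first $w(x)$ exits from $x$. Put
\[ \dv w(x)=\sum_{e\text{ leaving }x}N_w(e)-\sum_{e\text{ entering }x}N_w(e). \]
The \emph{odometer} of a collection of walks counts their exits from each vertex. For the odometer $w$ of a closed walk we have $\dv w=0$.

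\begin{lemma}\label{l.compare}
If $S=\{x:w(x)>w'(x)\}$ is finite, then $\sum_{x\in S}\dv w(x)\ge\sum_{x\in S}\dv w'(x)$.
\end{lemma}

\begin{proof}
Each sum is a net flow out of $S$. We have $N_w\ge N_{w'}$ on arcs leaving $S$ and $N_w\le N_{w'}$ on arcs entering $S$.
\end{proof}

For the rest of this section the graph is finite and has a \emph{sink} $\partial$, which carries no stack. View the stack at $x$ as a finite pile of $D_x$ arcs. If some of the top arcs form a directed cycle, we may \emph{pop} it by removing these arcs. Two cycles of top arcs that share a vertex are equal. After any sequence of pops, the set of remaining arcs is \emph{balanced}: each vertex has as many entering as leaving.

\begin{lemma}\label{l.returns}
Pop cycles until none is left, and let $v(y)$ be the number of arcs removed from the stack at $y$. Suppose that $v(x)<D_x$. If $w(\partial)=0$ and $\dv w=0$ off $\partial$, then $w(x)\le v(x)+1$.
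\end{lemma}

\begin{proof}
Follow top arcs from $x$. By balance we never reach an empty stack, and there is no cycle, so we reach $\partial$. Let $w'$ be $v$ plus the indicator of the nonsink vertices of this path. Then $\dv w'=1_{\{x\}}$ off $\partial$. If $w(x)>w'(x)$, then Lemma~\ref{l.compare} gives $0\ge1$.
\end{proof}

We will pop cycles in a special order. At each vertex $x\ne\partial$, \emph{mark} $\nu_x$ of the outgoing arcs and choose a quota $1\le q_x\le\nu_x$. Call $x$ \emph{full} once $q_x$ of its marked arcs have been removed. A \emph{protection rule} assigns to each set $X$ of nonsink vertices a set $V(X)$ of nonsink vertices, disjoint from $X$, so that $V(X')\subset V(X)$ whenever $X\subset X'$. Marks, quotas and rule are deterministic. Marks and quotas play no role at vertices outside $V(\emptyset)$.

Start with $X_0=\emptyset$. During round $t\ge1$, a vertex is \emph{frozen} if it is full and belongs to $V(X_{t-1})$. A cycle of top arcs is \emph{available} if it has no frozen vertex. Pop the first available cycle, in some fixed ordering of all cycles, and repeat until none is available. Then let $X_t$ consist of $X_{t-1}$ and the frozen vertices. When $X_t=X_{t-1}$, stop and call this set $X_\infty$.

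At that point nothing is frozen. So no cycle is left, and no vertex of $V(X_\infty)$ is full.

Call a set $H$ of arcs \emph{$X$-admissible} if it is balanced, contains all arcs into and out of $\partial$, and lacks at most $q_x$ marked arcs at each $x\in V(X)$. Since the protected sets decrease, the remaining arcs form an $X_{t-1}$-admissible set throughout round $t$. Write
\[ \cE_H(f)=\frac12\sum_{(x,y)\in H}(f(x)-f(y))^2 . \]

\begin{lemma}\label{l.key}
Let $A$ be a set of nonsink vertices, with integers $1\le\kappa_x\le\nu_x-q_x$ for $x\in A$. Suppose that
\begin{equation}\label{e.hardy}
\sum_{x\in A\cap V(X)}\kappa_x f(x)^2\le\cE_H(f)
\end{equation}
for all $X$, all $X$-admissible $H$ and all real $f$ with $f(\partial)=0$. Then for random rotors
\[ \PP(A\subset X_\infty)\le\exp\Big(-\sum_{x\in A}\frac{\kappa_xq_x}{4\nu_x}\Big). \]
\end{lemma}

\begin{proof}
We may assume that $A\subset V(\emptyset)$, since otherwise the probability is zero. Halt after the first round $\tau$ for which $X_\tau=X_{\tau-1}$ or $A\not\subset X_\tau\cup V(X_\tau)$. A vertex outside $X_\tau\cup V(X_\tau)$ is never frozen later, so $A\subset X_\infty$ if and only if $A\subset X_\tau$.

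For an integer $\lambda\ge0$, modify the experiment as follows. For each $x\in A$, shuffle $\lambda\kappa_x$ extra unmarked arcs from $x$ to $\partial$ into the stack at $x$, and discard them if $x$ becomes full. The extra arcs lie on no cycle. The original experiment is the case $\lambda=0$.

The \emph{record} of a run is its sequence of popped cycles, divided into rounds. Let $\Omega$ be the finite set of records that can occur for some $\lambda$. A record $\omega$ determines the sets $X_t$, the initial segment removed from each stack, and the set $H$ of original arcs remaining at the end. Let $W$ be the set of nonsink vertices that have an outgoing arc in $H$ and are not in $X_\tau\setminus X_{\tau-1}$. Let $A'=A\setminus X_\tau$. Because we did not halt earlier, $A'\subset V(X_{\tau-1})$. Hence no vertex of $A'$ is full, and $A'\subset W$.

We claim that for any $\lambda$ and any $\omega\in\Omega$, the record is $\omega$ if and only if
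\begin{enumerate}
\item[(i)] the stacks begin with the segments prescribed by $\omega$, extra arcs being discarded at the prescribed times; and
\item[(ii)] after these segments are removed, the top arcs at the vertices of $W$ contain no cycle.
\end{enumerate}
Both conditions are clearly necessary. Conversely, assume them. By (i) we can carry out the pops listed in $\omega$. Suppose that a cycle $C$ is available at some moment. If no later cycle of $\omega$ met $C$, then $C$ would still be on top at the end. Its vertices would still be unfrozen, since they lose no more arcs and protection only decreases. This contradicts (ii). So some later cycle of $\omega$ meets $C$, and the first one to do so equals $C$. Thus the available cycles at every moment can be read from $\omega$. They are the same as in a run that produces $\omega$, which proves the claim.

Let $\Delta_\omega$ be the matrix indexed by $W$ whose diagonal entries are the outdegrees in $H$, and whose $(x,y)$ entry for $x\ne y$ is minus the number of arcs of $H$ from $x$ to $y$. Let $K_\omega$ be diagonal, with entries $\kappa_x$ on $A'$ and $0$ elsewhere. Given (i), the top arcs are independent and uniform among the remaining arcs. By the directed matrix-tree theorem, the number of choices satisfying (ii) is $\det(\Delta_\omega+\lambda K_\omega)$. Therefore $\omega$ has probability
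\begin{equation}\label{e.record}
p_\lambda(\omega)=c(\omega)\det(\Delta_\omega+\lambda K_\omega)\prod_{x\in A}\ \prod_{i=0}^{s_x-1}\frac1{D_x-i+\lambda\kappa_x},
\end{equation}
where $c(\omega)>0$ does not depend on $\lambda$. Here, for $x\in A\setminus A'$, the number $s_x$ is the position $\sigma_x$ of the $q_x$th marked arc in the original stack. For $x\in A'$ it is one more than the number of arcs removed at $x$.

The identity $\sum_{\omega\in\Omega}p_\lambda(\omega)=1$ holds for all integers $\lambda\ge0$, so it is an identity of rational functions. For $i<s_x$ we have $D_x-i\ge\nu_x-q_x+1>\kappa_x$. We may therefore set $\lambda=-1$, and all denominators remain positive.

The determinants are then nonnegative too. Indeed, $H$ is balanced, so $f^T\Delta_\omega f=\cE_H(f)$ for $f$ supported on $W$. By \eqref{e.hardy} with $X=X_{\tau-1}$, we have $f^T(\Delta_\omega-K_\omega)f\ge0$. Thus $\Delta_\omega-K_\omega$ is a real matrix with no negative real eigenvalue, and its determinant is nonnegative.

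Now drop all records with $A'\neq\emptyset$ from the identity. For the others $K_\omega=0$, and comparing $p_{-1}$ with $p_0$ gives
\begin{equation}\label{e.ward}
\E\Big[1_{\{A\subset X_\infty\}}\prod_{x\in A}Y_x^{-1}\Big]\le1,
\qquad\text{where } Y_x=\prod_{i=0}^{\sigma_x-1}\Big(1-\frac{\kappa_x}{D_x-i}\Big).
\end{equation}
The variables $Y_x$ are independent, and $Y_x\le\prod_{i<\sigma_x}(D_x-i)/(D_x-i+\kappa_x)$. The mean of this last product is the probability that, when $\kappa_x$ extra arcs are shuffled in, none of them precedes the $q_x$th marked arc. The unmarked original arcs do not affect this event, so
\[ \E Y_x\le\prod_{i=0}^{q_x-1}\frac{\nu_x-i}{\nu_x-i+\kappa_x}\le\exp\Big(-\frac{\kappa_xq_x}{2\nu_x}\Big). \]
By Cauchy--Schwarz and \eqref{e.ward}, $\PP(A\subset X_\infty)^2\le\prod_{x\in A}\E Y_x$.
\end{proof}

\section{An energy estimate for boxes with holes}\label{s.energy}

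This section is deterministic and takes place in $\Z^3$. All constants are absolute. Fix
\[ L=2^{100},\qquad\gamma=2^{-90}. \]
The \emph{$k$-box} with index $z\in\Z^3$ is $L^kz+\{0,\dots,L^k-1\}^3$, and $k$ is its \emph{level}. Its \emph{children} are the $L^3$ boxes of level $k-1$ inside it.

Suppose that some sites, that is, some $0$-boxes, are declared \emph{bad}. A box of positive level is bad if at least two of its children are bad. All other boxes are \emph{good}. For a good box $Q$ define a probability measure $\mu_Q$ recursively. It is the point mass if $Q$ is a site, and otherwise it is the average of $\mu_P$ over the good children $P$ of $Q$. Its support $Q^\circ$ is the \emph{core} of $Q$. Thus $z\in Q^\circ$ exactly when all boxes between $\{z\}$ and $Q$, inclusive, are good.

For a real function $F$ on $\Z^3$, write $\mu_QF$ for its mean under $\mu_Q$. Let $\cD(F;U)$ be the sum of $(F(z)-F(z'))^2$ over the edges with both ends in $U$.

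\begin{lemma}\label{l.boxes}
If $Q$ and $Q'$ are good $k$-boxes sharing a face, then
\begin{equation}\label{e.face}
(\mu_QF-\mu_{Q'}F)^2\le\gamma^k\,\cD(F;Q^\circ\cup Q'^\circ).
\end{equation}
If $P$ is a good child of a good $(k+1)$-box $Q$, then
\begin{equation}\label{e.child}
(\mu_PF-\mu_QF)^2\le6L^3\gamma^k\,\cD(F;Q^\circ).
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{e.face} by induction, the case $k=0$ being trivial. The children of $Q$ and $Q'$ are the cells of a $2L\times L\times L$ grid. At most two cells are bad, so the good cells form a connected set. Give each good cell $P$ the value $\mu_PF$, and let $E$ be the sum of squared differences over adjacent good cells. By induction,
\[ E\le6\gamma^{k-1}\cD(F;Q^\circ\cup Q'^\circ). \]
By Cauchy--Schwarz along a path, any two values differ by at most $(2L^3E)^{1/2}$.

Choose $L^2-2$ rows of length $2L$ with no bad cell. Let $\beta$ and $\beta'$ be the average values of the cells of these rows in $Q$ and in $Q'$. Comparing each cell in $Q$ with the cell $L$ steps further along its row gives
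\[ (\beta-\beta')^2\le\frac{L^2E}{L(L^2-2)}\le\frac{2E}L . \]
The chosen rows omit at most a fraction $2/L^2$ of the good children of $Q$, so $|\beta-\mu_QF|\le2(2E/L)^{1/2}$. The same holds for $Q'$. Hence $(\mu_QF-\mu_{Q'}F)^2\le50E/L$, and \eqref{e.face} follows because $300/L\le\gamma$.

For \eqref{e.child}, join $P$ to any other good child of $Q$ by a path of at most $L^3$ distinct good children. Apply \eqref{e.face} and Cauchy--Schwarz, and then average over the other child.
\end{proof}

A \emph{chain} $\Gamma$ is a sequence of distinct boxes $Q_1,\dots,Q_\ell$, of levels $k_1,\dots,k_\ell$, such that:
\begin{enumerate}
\item[(C1)] two consecutive boxes either have the same level and share a face, or one is a child of the other;
\item[(C2)] if one box of $\Gamma$ contains another, then all boxes between them belong to $\Gamma$;
\item[(C3)] $\sum_{j\ge i}(2\gamma)^{k_j}\le2^{-k_i}$ for every $i$.
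\end{enumerate}
The chain is \emph{intact} if all its boxes are good, and its core is then $\Gamma^\circ=\bigcup_iQ_i^\circ$. By (C2), an intact chain satisfies $\Gamma^\circ\cap Q_i=Q_i^\circ$.

Call a set of sites \emph{sparse} if it has at most $2^k$ points in each $k$-box, for every $k$.

\begin{lemma}\label{l.chain}
There is a constant $C_0\ge1$ with the following property. If $\Gamma$ is intact and $F$ vanishes on its last box, then for every $i$ and every sparse $Z\subset Q_i$,
\[ 2^{k_i}(\mu_{Q_i}F)^2\le C_0\,\cD(F;\Gamma^\circ)
\qquad\text{and}\qquad
\sum_{z\in Z\cap\Gamma^\circ}F(z)^2\le C_0\,\cD(F;\Gamma^\circ). \]
\end{lemma}

\begin{proof}
Let $E_j=\cD(F;Q_j^\circ\cup Q_{j+1}^\circ)$. A site lies in at most one box of each level, so $\sum_j2^{-k_j}E_j\le C\cD(F;\Gamma^\circ)$. By Lemma~\ref{l.boxes} and Cauchy--Schwarz,
\[ (\mu_{Q_i}F)^2\le C\Big(\sum_{i\le j<\ell}(\gamma^{k_j}E_j)^{1/2}\Big)^2
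\le C\sum_{j\ge i}(2\gamma)^{k_j}\sum_{j<\ell}2^{-k_j}E_j . \]
The first inequality now follows from (C3).

For $z\in Q_i^\circ$, let $P_k(z)$ be the $k$-box containing $z$. By \eqref{e.child} and Cauchy--Schwarz,
\[ F(z)^2\le2(\mu_{Q_i}F)^2+C\sum_{k=1}^{k_i}(2\gamma)^k\,\cD(F;P_k(z)^\circ). \]
Sum over $z\in Z\cap\Gamma^\circ=Z\cap Q_i^\circ$. By sparseness the total is at most
\[ 2^{k_i+1}(\mu_{Q_i}F)^2+C\sum_{k\ge1}(4\gamma)^k\,\cD(F;Q_i^\circ). \qedhere \]
\end{proof}

A \emph{witness} in a $0$-box is that box itself. A witness in a $(k+1)$-box is a union of witnesses in two distinct children. Every bad box has a witness made of bad sites. By induction, a witness in a $k$-box is sparse and has $2^k$ points, and a $k$-box has at most $L^{6(2^k-1)}$ witnesses.

\section{Transience: Proof of Theorems~\ref{t.transient} and~\ref{t.general}}\label{s.transient}

Consider a graph containing a cubic lattice of thickness $M=mb\ge M_0$. Form a finite graph by identifying all but finitely many vertices to a sink $\partial$ and deleting loops. For use in the next section, we also allow a finite union of blocks outside the sink to be identified to one further vertex $a$. This vertex gets an independent uniform stack. The vertices other than $\partial$ and $a$ are \emph{ordinary}, and they keep their stacks.

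At each ordinary vertex $x$ in a block, mark $m$ arcs to each vertex of the six neighboring blocks. Thus $\nu_x=6M$. Set $q_x=\lfloor M/4\rfloor$.

Fix finitely many chains covering disjoint regions of $\Z^3$, such that the blocks of the last box of each chain lie in the sink. Given $X$, declare a site $z$ bad if $B_z$ contains an ordinary vertex of $X$. Put an ordinary vertex in $V(X)$ if and only if it lies in $B_z$ for some $z$ in the core of an intact chain. This is a protection rule. The next two lemmas hold however the rule is extended to $a$.

\begin{lemma}\label{l.blocks}
Let $H$ be $X$-admissible and let $f$ be a function on the finite graph. Choose any $x_z\in B_z$ for each $z$, and put $F(z)=f(x_z)$. Then
\[ \sum_{\Gamma\text{ intact}}\cD(F;\Gamma^\circ)\le\frac{72}M\,\cE_H(f). \]
\end{lemma}

\begin{proof}
Let $z,z'$ be neighbors in the core of an intact chain. Let $E$ be the sum of $(f(x)-f(y))^2$ over the arcs of $H$ between $B_z$ and $B_{z'}$, in both directions. It suffices to show that $|F(z)-F(z')|\le6(E/M)^{1/2}$.

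Suppose that $B_z$ is not part of $a$. Each $x\in B_z$ is protected or in the sink, so it retains at least $3M/4$ of its $M$ lattice arcs into $B_{z'}$. Here we count deleted loops as retained, since they contribute zero. In particular $f$ changes by at most $2(E/M)^{1/2}$ along one of these arcs. For distinct $x,x'\in B_z$, pair their lattice arcs into $B_{z'}$ so that paired arcs have the same head. At least $M/2$ pairs are retained, whence $\frac M2(f(x)-f(x'))^2\le2E$. So $f$ varies by at most $2(E/M)^{1/2}$ on $B_z$.

The same reasoning applies to $B_{z'}$. On a block that is part of $a$ we have $f=f(a)$. The claimed bound follows in every case.
\end{proof}

\begin{lemma}\label{l.broken}
If $M_0$ is large enough, then the following holds. For any $j$ of the chains, all of whose boxes have level at least $k$, the probability that none of them is intact for $X=X_\infty$ is at most $\exp(-2^kj)$.
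\end{lemma}

\begin{proof}
In each of the $j$ chains choose a box and a witness in that box. For each site $z$ of these witnesses choose an ordinary vertex $x_z\in B_z$, and let $A$ be the set of chosen vertices. If none of the $j$ chains is intact, then $A\subset X_\infty$ for some such choice.

Fix a choice. By Lemmas~\ref{l.chain} and~\ref{l.blocks}, inequality \eqref{e.hardy} holds with $\kappa_x=\lfloor M/(72C_0)\rfloor$. Lemma~\ref{l.key} gives $\PP(A\subset X_\infty)\le e^{-cM|A|}$ for an absolute constant $c>0$.

By (C3), a chain has at most $(2\gamma)^{-i}\le L^{2^i}$ boxes of level $i$. Since $b\le M$, summing over all choices bounds the probability by
\[ \Big(\sum_{i\ge k}\big(L^7Me^{-cM}\big)^{2^i}\Big)^j . \]
This is at most $\exp(-2^kj)$ once $L^7Me^{-cM}\le1/10$.
\end{proof}

From now on fix $M_0\ge144C_0$ large enough for Lemma~\ref{l.broken}.

\begin{proof}[Proof of Theorem~\ref{t.general}]
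Fix $k\ge1$. Let $Q$ be the $k$-box containing $0$, and let $B(Q)=\bigcup_{z\in Q}B_z$. Exhaust the graph by finite sets $\Lambda\supset B(Q)$, and take the complement of $\Lambda$ as the sink.

Use a single chain. It consists of the boxes containing $0$ of levels $k,\dots,K$, followed by the $K$-box with index $(1,0,0)$, where $K$ is so large that the blocks of this last box miss $\Lambda$. By Lemma~\ref{l.broken}, the chain is intact at the end with probability at least $1-e^{-2^k}$. In that case some vertex of $B(Q)$ belongs to $V(X_\infty)$, and its stack is not emptied.

Suppose that the walk is recurrent. At a sufficiently late return to its starting point, its odometer $w$ has finite support, satisfies $\dv w=0$, and exceeds $D_x$ at every $x\in B(Q)$. By Lemma~\ref{l.returns}, all stacks in $B(Q)$ are then emptied as soon as $\Lambda$ contains the support of $w$. By Fatou's lemma, recurrence has probability at most $e^{-2^k}$. Let $k\to\infty$.
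\end{proof}

Theorem~\ref{t.transient} follows by taking the blocks
\begin{equation}\label{e.blocks}
B_z=\big(r'z+\{0,\dots,r'-1\}^3\big)\times\{0\}^{d-3},\qquad r'=\lceil r/4\rceil .
\end{equation}
Points of neighboring blocks are at $\ell^1$ distance at most $4r'-3\le r$, so the thickness is $m(r')^3\ge rm/4$.

\section{The escape rate: Proof of Theorem~\ref{t.rate}}

We now work on $\Z^d_{r,m}$, with degree $D$ and the blocks \eqref{e.blocks}. Constants may depend on $d,r,m$, and $n$ is large. Write $\B(y,t)$ for the lattice points at Euclidean distance less than $t$ from $y$. Let $g(x)$ be the expected number of visits to $x$ by simple random walk from $o$, so that $\alpha=1/g(o)$.

As in \cite{FGLP}, we study the odometer $u=u_n^R$ of $n$ particles that start at $o$ and stop only on leaving $\B(o,R)$. It satisfies $\dv u=n1_{\{o\}}$ in this ball and vanishes outside. Our goal is to show that $u(o)$ is close to $ng(o)$ however large $R$ is. We will see that an excess at $o$ produces two sets between which at most $n$ particles can cross. We first build the candidates for these sets and show that such a bottleneck is unlikely.

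Let $h=L^{k_0}$ be the largest power of $L$ not exceeding $n^{9/20}$, and put
\[ N=20\lceil\sqrt n\rceil,\qquad s=Nh. \]
Thus $s$ is of order $n^{19/20}$.

Consider the points $p=(p_1,p_2,N)$ in which $p_1,p_2\in[0,N)$ are multiples of $10$. Their number is between $4n$ and $16n$. For each $p$ choose a monotone lattice path from $p$ to $Lp$ that stays within $\ell^\infty$ distance $1$ of the straight segment. The \emph{cone} of $p$ is the following infinite sequence of boxes: first the $k_0$-boxes indexed by this path, then the $(k_0+1)$-boxes indexed by it, and so on. It satisfies (C1), and it has of order $\sqrt n$ boxes of each level. Every site $y$ in the cone satisfies
\[ |y_i/y_3-p_i/N|\le4/(N-2)<5/N\qquad(i=1,2), \]
so different cones cover disjoint regions.

The \emph{stations} of a cone are its first box and every $\lceil n^{3/10}\rceil$th box after it, up to and including the first such box of side at least $n$. A cone has at most $Cn^{1/5}\log n$ stations, each of side at most $Ln$. The \emph{terminal} of a station is the $k_0$-box containing its corner with the largest coordinates. We take $R$ so large, depending on $n$, that $\B(o,R/2)$ contains $\B(o,8rs)$ and the blocks of all terminals.

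Each station gives rise to a \emph{segment}. The segment starts at the terminal, climbs through its ancestors to the station, follows the cone to the next station, and descends to the terminal there. The segment of the last station instead follows the cone until it reaches a box whose blocks lie outside $\B(o,R)$.

Every segment is a chain. To check this, note that in a $k$-box of a cone the third coordinate lies in $[NL^k,(LN+1)L^k)$. So two nested boxes of a cone differ by one level. Also, the boxes used in climbing to a station or descending from it miss all boxes of the cone of lower level than that station. This gives distinctness and (C2).

For (C3), first take a box of side at most $Ln$. The sum in (C3) is at most
\[ Cn^{3/10}h^{-0.89}+C\sqrt n\,n^{-0.89}\le Cn^{-1/10}, \]
whereas $2^{-k_i}\ge\frac12n^{-1/100}$. For a box of side $L^k>Ln$, the sum is at most $C\sqrt n\,L^{-0.89k}\le2^{-k}$.

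A \emph{selection} is a choice of $n$ segments from $n$ different cones. There are at most $n^{16n}$ selections. Given one, let $S$ be the union of the blocks of the first boxes of its segments. Let $T$ be the union of the blocks of the last boxes, together with the complement of $\B(o,R)$.

Starting from the initial stacks, send one particle along each arc leaving $S$, and let the particles perform rotor walk until they hit $S\cup T$. Let $\cross(S,T)$ be the number that stop in $T$. By the abelian property \cite[Lemma 3.9]{HLMPPW}, this number does not depend on the order in which the particles move. As observed in \cite{BP}, no arc is used twice: the tail $x$ of the first repeated arc would have been entered more than $D_x$ times.

\begin{lemma}\label{l.cross}
With probability at least $1-e^{-n}$, every selection has $\cross(S,T)>n$.
\end{lemma}

\begin{proof}
Fix a selection. Identify $S$ to a vertex $a$ and $T$ to the sink, and use the protection rule of Section~\ref{s.transient} for the $n$ selected segments. The isoperimetric inequality in $\Z^3$ gives $D_a\ge(nh^3)^{2/3}\ge n^{3/2}$. Mark all arcs at $a$ and set $q_a=\lceil D_a/4\rceil$. Put $a\in V(X)$ when $a\notin X$ and at least $n/2$ of the segments are intact.

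In Lemma~\ref{l.blocks}, the function $F$ equals $f(a)$ on the first box of each segment. Together with the first inequality of Lemma~\ref{l.chain}, this shows that whenever $a\in V(X)$ and $f(\partial)=0$,
\[ \frac n2\,2^{k_0}f(a)^2\le\frac{72C_0}M\,\cE_H(f)\le\frac12\cE_H(f). \]
So Lemma~\ref{l.key} applies to $A=\{a\}$ with $\kappa_a=n2^{k_0}\le D_a-q_a$. Combining it with Lemma~\ref{l.broken} gives
\begin{equation}\label{e.a}
\PP\big(a\notin V(X_\infty)\big)\le e^{-\kappa_a/16}+2^ne^{-\kappa_a/2}.
\end{equation}

Now send the $D_a$ particles one at a time, in the order of the stack at $a$. Let $\mathcal R$ be the event that the first $q_a+1$ of them all return to $a$. On $\mathcal R$, Lemma~\ref{l.returns} shows that popping removes at least $q_a$ arcs at $a$, so $a\notin V(X_\infty)$.

Each step from an ordinary vertex follows a uniformly chosen unused arc. The paths would have the same joint law if each ordinary vertex instead carried an independent uniform bijection from entering arcs to leaving arcs. In that description, the destination of each arc out of $a$ is determined without reference to the stack at $a$. Consequently, given that $\cross(S,T)=j$, the particles that cross form a uniform $j$-element subset of the $D_a$ particles. For $j\le n$ this gives
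\[ \PP\big(\mathcal R\mid\cross(S,T)=j\big)=\prod_{i=0}^{j-1}\frac{D_a-q_a-1-i}{D_a-i}\ge2^{-n}. \]
Hence $\PP(\cross(S,T)\le n)$ is at most $2^n$ times the right side of \eqref{e.a}. Since $\kappa_a=nh^{1/100}\ge n^{1.004}$, a union bound over selections completes the proof.
\end{proof}

The remaining two lemmas hold for arbitrary stacks. We use the following standard facts about symmetric random walks of finite range \cite[Sections 4.3 and 6.3]{LL}. First,
\[ g(x)\le C(1+|x|)^{2-d},\qquad |g(x)-g(x')|\le C(1+|x|)^{1-d}\quad\text{for neighbors }x,x'. \]
Second, let $\varphi$ be harmonic on $\B(y,t)$ and nonnegative on this ball and its neighbors, with $t$ large. Then for $x\in\B(y,t/2)$,
\begin{equation}\label{e.harnack}
c\varphi(y)\le\varphi(x)\le C\varphi(y),\qquad|\varphi(x)-\varphi(y)|\le C\varphi(y)|x-y|/t .
\end{equation}
The next lemma is a local form of the odometer estimates in \cite{LP,FGLP}.

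\begin{lemma}\label{l.harmonic}
Let $t\ge\sqrt n$ and $\B(y,t)\subset\B(o,R)$, where $y=o$ or $|y|\ge3t$. There is a function $\varphi$, harmonic on $\B(y,t)$ and nonnegative on this ball and its neighbors, such that $|u-ng-\varphi|\le Ct$ everywhere.
\end{lemma}

\begin{proof}
For an arc $e=(v,v')$ write $N_u(e)=u(v)/D+\varepsilon(e)$, so that $|\varepsilon(e)|\le1$. Define
\[ \psi(x)=\sum_{e=(v,v')}\varepsilon(e)\big(g(x-v)-g(x-v')\big), \]
where the sum is over arcs with an endpoint in $\B(y,t)$. The gradient bound for $g$ gives $|\psi|\le Ct$.

Let $\Delta$ be the transition operator of simple random walk minus the identity. Then $-\Delta g=1_{\{o\}}$, and on $\B(y,t)$ we have $-\Delta(u+\psi)=\dv u=n1_{\{o\}}$. So $u+\psi-ng$ is harmonic there. On the outer boundary of the ball, $ng\le Cn/t\le Ct$. By the minimum principle, $\varphi=u+\psi-ng+C't$ is nonnegative for a suitable constant $C'$.
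\end{proof}

\begin{lemma}\label{l.excess}
There is a constant $C_1$ such that if $u(o)\ge ng(o)+C_1s$, then some selection has $\cross(S,T)\le n$.
\end{lemma}

\begin{proof}
Let $U=u(o)-ng(o)$. Apply Lemma~\ref{l.harmonic} and \eqref{e.harnack} to $\B(o,8rs)$. If $C_1$ is large, we obtain
\[ u\ge c_1U\ \text{ on }\B(o,4rs),\qquad u\le CU\ \text{ on }\B(o,4rs)\setminus\B(o,\sqrt n), \]
for a constant $c_1>0$. The lower bound applies in particular to the blocks of the first terminal of each cone.

The upper bound extends to all points outside $\B(o,\sqrt n)$. To see this, round it up to a multiple $U'$ of $D$, and consider the first vertex outside $\B(o,4rs)$ to make more than $U'$ exits. Each arc into it has been used at most $U'/D$ times. So it has received at most $U'$ particles, a contradiction.

Next let $y$ lie in a block of a terminal, so that $|y|\ge s$. Apply Lemma~\ref{l.harmonic} and \eqref{e.harnack} to $\B(y,t)$ with $t=sn^{-1/4}$. We have $\varphi(y)\le CU$, and $ng\le Ct$ on this ball. Hence on the blocks of that terminal, $u$ varies by at most
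\begin{equation}\label{e.osc}
C(t+Uh/t)\le CUn^{-1/4}.
\end{equation}

Let $\theta$ be a multiple of $D$ with $0\le\theta<c_1U-D$. Call a terminal \emph{high} if $u>\theta+D$ on all its blocks, \emph{low} if $u\le\theta$ on all its blocks, and \emph{mixed} otherwise. By \eqref{e.osc}, each terminal is mixed for at most a fraction $Cn^{-1/4}$ of the values of $\theta$. A cone has at most $Cn^{1/5}\log n$ terminals. By averaging, we can fix $\theta$ so that at least $n$ cones have no mixed terminal.

The first terminal of every cone is high. In each of these $n$ cones, select the segment that starts at the last high terminal. For this selection, $u>\theta+D$ on $S$ and $u\le\theta$ on $T$.

Let $w$ equal $D$ on $S$ and $0$ on $T$, and elsewhere let it be the odometer of the experiment defining $\cross(S,T)$. Then $\dv w=0$ off $S\cup T$, and $\sum_{x\in S}\dv w(x)=\cross(S,T)$. Adding $\theta$ to $w$ adds $\theta/D$ to the flow on every arc, so it does not change $\dv w$. The set $S'=\{u>w+\theta\}$ contains $S$ and misses $T$. By Lemma~\ref{l.compare},
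\[ n\ge\sum_{x\in S'}\dv u(x)\ge\sum_{x\in S'}\dv w(x)=\cross(S,T). \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.rate}]
By the abelian property, $u_n^R(o)$ is nondecreasing in $R$. Call its limit $u_n$. Lemma~\ref{l.harmonic} with $y=o$ and $t=\sqrt n$ gives $u_n\ge ng(o)-C\sqrt n$. Lemmas~\ref{l.cross} and~\ref{l.excess} hold for all large $R$, so
\[ \PP\big(u_n>ng(o)+C_1s\big)\le e^{-n}. \]
By Borel--Cantelli, almost surely
\begin{equation}\label{e.un}
u_n=n/\alpha+O(n^{19/20}).
\end{equation}

Let $I_R(j)$ be the number of particles that leave $\B(o,R)$ when $j$ particles are released in turn, each stopped on returning to $o$ or leaving the ball. By definition, $I_R(j)\ge n$ if and only if $u_n^R(o)\le j$. For any stacks, $I_R(j)\to I(j)$ as $R\to\infty$ (\cite[Lemma 18]{HP}; see also \cite[Lemma 3]{FGLP}). Therefore $I(j)\ge n$ if and only if $u_n\le j$. Inverting \eqref{e.un} completes the proof.
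\end{proof}

\section{Some open questions}

\begin{itemize}
\item Is rotor walk with random rotors transient on the nearest neighbor lattice $\Z^3$, where the period is $6$? Lemma~\ref{l.key} holds on every finite graph, but our protection rule needs a large supply of arcs.

\item Which prescribed mechanisms satisfy Theorems~\ref{t.transient} and~\ref{t.rate} when only the initial rotors are random? Formula \eqref{e.record} depends on the unread part of each stack being in uniform order.

\item Are random rotors recurrent on $\Z^2_{r,m}$ for all $r$ and $m$?

\item Take a Cayley graph on which random walk is transient, and replace each edge by $m$ parallel edges. Are random rotors transient for large $m$?

\item What is the true order of $I(n)-\alpha n$?
\end{itemize}

\end{document}
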